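\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\wT}{\widetilde T}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\voct}{v_{\rm oct}}
\newcommand{\vtet}{v_{\rm tet}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{The Volume Density Conjecture and geometrically maximal knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

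\begin{document}

\begin{abstract}
We prove that if the diagrams of hyperbolic alternating links converge locally to a biperiodic alternating link, then their volumes per crossing converge to that of its quotient in the thickened torus. This establishes the Volume Density Conjecture of Champanerkar, Kofman and Purcell. We also show that a sequence of alternating links is geometrically maximal if and only if its diagrams converge locally to the infinite square weave.
\end{abstract}

\maketitle

\section{Introduction}

A diagram of a hyperbolic link determines the geometry of its complement, but it does so through a global system of equations. It is natural to ask how much of that geometry can be read from small pieces of the diagram. In this paper, we answer this question for the volume of alternating links whose diagrams are almost periodic.

Let $\vtet\approx1.01494$ and $\voct\approx3.66386$ be the volumes of the regular ideal tetrahedron and octahedron. By an observation of D.~Thurston, the \emph{volume density} $\vol(K)/c(K)$ of a hyperbolic link with crossing number $c(K)$ is at most $\voct$. Following Champanerkar, Kofman and Purcell \cite{gmax}, a sequence $K_n$ with $c(K_n)\to\infty$ is \emph{geometrically maximal} if its volume densities tend to $\voct$. It is \emph{diagrammatically maximal} if $2\pi\log\det(K_n)/c(K_n)\to\voct$.

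Their examples are modeled on the \emph{infinite weave} $\W$, the alternating link that projects to the square grid. More generally, let $\LL\subset\R^2\times I$ be an alternating link with connected projection that is \emph{biperiodic}, that is, invariant under a lattice of translations. Let $L\subset T^2\times I$ be its alternating quotient, with $c(L)$ crossings. We write $G(\cdot)$ for a projection graph, always regarded as a plane graph, and we take alternating diagrams to be reduced. The links $K_n$ \emph{F{\o}lner converge} to $\LL$ if there are subgraphs $G_n\subset G(K_n)$ that form a nested exhaustion of $G(\LL)$ by connected subgraphs, with $|\partial G_n|/|G_n|\to0$ and $|G_n|/c(K_n)\to1$.

The main theorem of \cite{gmax} states that hyperbolic alternating links that F{\o}lner converge to $\W$ are geometrically maximal, provided that their diagrams contain no cycle of tangles. The same authors later proposed the following.

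\begin{conjecture}[Volume Density Conjecture {\cite[Conjecture 6.5]{gbal}}]\label{conj}
If hyperbolic alternating links $K_n$ F{\o}lner converge to a biperiodic alternating link $\LL$, then their volume densities converge to $\vol((T^2\times I)-L)/c(L)$.
\end{conjecture}

We prove this conjecture under a weaker notion of convergence, that of Benjamini and Schramm \cite{BS}.

\begin{define}\label{def:local}
Let $B(x,R)$ be the subgraph of a projection graph spanned by the crossings within distance $R$ of $x$. A crossing $x$ of $K$ is \emph{$R$--good} if $B(x,R)$ is isomorphic, as a rooted plane graph and up to reflection, to a ball $B(x',R)$ in $G(\LL)$. We say that $K_n$ \emph{converges locally} to $\LL$ if, for every $R$, the proportion of $R$--good crossings of $K_n$ tends to $1$.
\end{define}

F{\o}lner convergence implies local convergence, since only $O(|\partial G_n|)$ crossings lie within a fixed distance of $\partial G_n$. Local convergence also allows diagrams made of many separate periodic patches.

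\begin{theorem}\label{thm:main}
Let $\LL$ be any biperiodic alternating link, with alternating quotient $L$. If hyperbolic alternating links $K_n$ converge locally to $\LL$, then
\[
\lim_{n\to\infty}\frac{\vol(K_n)}{c(K_n)}=\frac{\vol((T^2\times I)-L)}{c(L)}.
\]
In particular, Conjecture~\ref{conj} is true.
\end{theorem}

For example, if $\LL$ projects to the tiling $3.4.6.4$, then the limit is $(10\vtet+3\voct)/6$ by \cite[Theorem 3.5]{gbal}. For $\LL=\W$, Theorem~\ref{thm:main} removes the hypothesis on cycles of tangles from \cite[Theorem 1.4]{gmax}. The hypothesis that remains cannot be weakened, because it is also necessary.

\begin{theorem}\label{thm:max}
Let $K_n$ be hyperbolic links with $c(K_n)\to\infty$, given by minimal crossing diagrams.
\begin{enumerate}
\item If $K_n$ is geometrically maximal, then $K_n$ converges locally to $\W$, and all but $o(c(K_n))$ edges of its diagram join an overcrossing to an undercrossing.
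\item If the $K_n$ are alternating, then $K_n$ is geometrically maximal if and only if it converges locally to $\W$.
\end{enumerate}
\end{theorem}

Question 1.6 of \cite{gmax} asks whether the two kinds of maximality coincide. For alternating links, we obtain one of the two implications.

\begin{corollary}\label{cor:det}
Every geometrically maximal sequence of alternating links is diagrammatically maximal.
\end{corollary}

\subsection{Earlier work and method}
The proof in \cite{gmax}, based on ideas of Agol, cuts the link complement along both checkerboard surfaces and applies the Agol--Storm--Thurston inequality \cite{AST}. This bounds the volume below by that of two right-angled polyhedra. The bound is asymptotically sharp when the checkerboard surfaces of $\LL$ are totally geodesic, and in \cite{gbal} it was applied to a second example, the triaxial link. As far as we know, these are the only two alternating links $\LL$ that have been treated. Kwon \cite{Kwon} proved an analog for fully augmented links, which are also right-angled. The analog of Conjecture~\ref{conj} for the determinant is due to Champanerkar and Kofman \cite{CK}.

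Our lower bound needs no explicit knowledge of the geometry of $L$. We use the nonpositively curved Dehn complex of an alternating link \cite{Weinbaum,Wise} to transplant small pieces of the volume cocycle of $L$ to $K$, and we add these pieces up. Summing cocycles over projections is familiar in bounded cohomology; see, e.g., \cite{HO}. We do not show that the resulting cocycle is bounded. We show that it exceeds $\vtet$ by at most a small multiple of the combinatorial size of a simplex. We then evaluate it on W.~Thurston's smeared cycle \cite{Thurston}, whose total combinatorial size we prove to be $O(c(K))$.

\subsection{What remains open}
We do not prove the converse of Corollary~\ref{cor:det}, nor the conjectured bound $2\pi\log\det(K)\le\voct\,c(K)$ of \cite[Conjecture 1.1]{gmax}. Our lower bound uses that the whole diagram is alternating, so it does not answer \cite[Question 1.7]{gmax}. It also uses periodicity, and leaves open the following.

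\begin{question}
Do volume densities converge along every Benjamini--Schramm convergent sequence of reduced alternating diagrams of hyperbolic links?
\end{question}

\subsection{Organization}
Section~\ref{sec:complex} introduces the Dehn complex and the charts that compare $K$ with $L$. Section~\ref{sec:model} relates the Dehn complex of $L$ to its hyperbolic structure. The two estimates behind the lower bound are proved in Section~\ref{sec:lower}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:conv}, and Theorem~\ref{thm:max} and Corollary~\ref{cor:det} in Section~\ref{sec:max}.

\section{Alternating diagrams and square complexes}\label{sec:complex}

Until Section~\ref{sec:max}, $K$ is a hyperbolic link with a reduced alternating diagram, and $M=S^3-K=\HH^3/\Gamma_K$. The diagram is connected and prime \cite{Menasco}, so
\begin{equation}\label{eq:prime}
\text{four distinct faces meet at each crossing, and two faces share at most one edge.}
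\end{equation}
The faces of $\LL$ are bounded disks. If $\LL$ is a local limit of such diagrams, it therefore inherits \eqref{eq:prime}, and we assume this from now on. Then $N=(T^2\times I)-L$ is a finite volume hyperbolic manifold $\HH^3/\Gamma_L$ by \cite[Theorem 4.2]{HP}. We omit the subscripts $K$ and $L$ in statements that apply to both.

\subsection{The triangulation}
Place one \emph{pole} above the projection surface and one below it. For each corner of each face, take a tetrahedron spanned by the two poles and two \emph{link vertices}, one on each strand of the crossing at that corner. The edge joining the poles passes through the face, and is called \emph{stellating}. The four tetrahedra at a crossing form D.~Thurston's octahedron, and the tetrahedra at a face form a bipyramid around the stellating edge. This gives an oriented triangulation $T$ with four tetrahedra per crossing; see \cite{Weeks,Adams,gbal}. Deleting the link vertices from $T_K$ gives $M$, and deleting all vertices from $T_L$ gives $N$.

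Let $\wT$ be the lift of $T$ to the universal cover, with the deleted vertices restored. Let $\Omega$ be its vertex set, and $V\subset\Omega$ the set of poles. Define an equivariant map $p\colon\Omega\to\HH^3\cup\partial\HH^3$ by sending each deleted vertex to its parabolic fixed point. The poles of $\wT_K$ are sent to arbitrary points of $\HH^3$, equivariantly.

Each tetrahedron $t$ now straightens to a geodesic simplex $p(t)$. These simplices form a locally finite cycle, which has degree one deep in the cusps and hence everywhere. So if $\deg_t(x)\in\{0,\pm1\}$ is the signed indicator function of $p(t)$, then
\begin{equation}\label{eq:deg}
\sum_{t\in\wT}\deg_t(x)=1\quad\text{for almost every }x\in\HH^3.
\end{equation}
In particular, with signed volumes,
\begin{equation}\label{eq:vol}
\vol(\HH^3/\Gamma)=\sum_{t\in T}\vol(p(t)).
\end{equation}

By a \emph{cocycle} we mean a $\Gamma$--invariant alternating function $\kappa\colon\Omega^4\to\R$ with zero coboundary, and we write $\langle\kappa,T\rangle=\sum_{t\in T}\kappa(t)$. Moving the images of the poles changes the volume cocycle by a coboundary. Thus \eqref{eq:vol} remains true when the poles of $\wT_K$ are sent to $\partial\HH^3$.

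\subsection{The Dehn complex}
The four stellating edges of an octahedron bound a square, which cuts it into two pyramids with apexes at link vertices. Let $X$ be the union of these squares in $\wT$. Its vertex set is $V$, and its edges are the stellating edges.

We use standard facts about CAT(0) cube complexes; see \cite{Chepoi,Wise}. Distances and geodesics are taken in the $1$--skeleton, so the distance between two vertices is the number of hyperplanes separating them. Finite sets have finite convex hulls, and any three vertices have a median. Finitely many pairwise intersecting convex subcomplexes have a common vertex. A combinatorial map between CAT(0) cube complexes that embeds each vertex link as a full subcomplex is an embedding with convex image.

Each vertex $a$ has a unique nearest vertex $\pi_C(a)$ in a convex subcomplex $C$, called its \emph{gate}. A hyperplane separates $\pi_C(a)$ from $\pi_C(b)$ exactly when it crosses $C$ and separates $a$ from $b$. Hence $\pi_C$ takes geodesics to geodesics, up to repeated vertices. If $C'\subset C$ is convex, then $\pi_{C'}\pi_C=\pi_{C'}$.

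The first assertion of the next lemma is essentially due to Weinbaum \cite{Weinbaum}.

\begin{lemma}\label{lem:cat}
$X$ is a CAT(0) square complex. Its hyperplanes have two colors, and hyperplanes of the same color do not cross. For each link vertex $\xi$, the bases of the pyramids with apex $\xi$ form a convex subcomplex $P_\xi$. It is isomorphic to the square tiling of the plane, and the stabilizer of $\xi$ acts on it by translations.
\end{lemma}

\begin{proof}
The complement of the link vertices in $\wT$ is simply connected and deformation retracts onto $X$. The edges of $X$ at an upper pole correspond to the faces of $K$, or of $\LL$. The corners of squares at that pole correspond to the ends at which an edge of the diagram passes under a crossing. By alternation, each edge has exactly one such end. So the link of the pole is the dual graph of the diagram, and the same holds at a lower pole. This graph is bipartite, and it is simple by \eqref{eq:prime}. Hence $X$ is CAT(0). The checkerboard coloring of the faces colors the hyperplanes.

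The link of $\xi$ is a plane tiled by cross-sections of pyramids. Four of these meet at each vertex, and they map to the $4$--cycle of faces around a crossing. A $4$--cycle in a simple bipartite graph is a full subgraph, so the tiling embeds in $X$ with convex image. The stabilizer of $\xi$ acts on it freely and preserves orientation, so it acts by translations.
\end{proof}

\subsection{Markings and charts}
A \emph{marking} of $K$ is a family of disjoint sets of crossings, called \emph{patches}, together with an isomorphism from the plane graph spanned by each patch to a subgraph of $G(\LL)$. Each isomorphism may reflect the plane, and it must either preserve all crossings or switch them all. A crossing $x$ is \emph{$R$--deep} if $B(x,R)$ lies in one patch.

\begin{lemma}\label{lem:mark}
Suppose $K_n$ converges locally to $\LL$, and fix $R$ and $\eps>0$. For large $n$, there is a marking of $K_n$ with at least $(1-\eps)c(K_n)$ crossings that are $R$--deep.
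\end{lemma}

\begin{proof}
We use the random partition of \cite{CKR}. The graph $G(\LL)$ has polynomial growth and finitely many vertices up to translation. So there is $r>R$ with $|B(x',r-R)|\ge(1-\eps/2)|B(x',r+R)|$ for all its vertices $x'$.

Order the crossings of $K_n$ at random, and assign each crossing $x$ to the first crossing of $B(x,r)$. If $w$ is $(r+1)$--good, let the crossings assigned to $w$ form a patch, with the isomorphism given by Definition~\ref{def:local} on $B(w,r+1)$. Both diagrams alternate, so this isomorphism preserves all crossings of $B(w,r)$ or switches them all.

A $(2r+1)$--good crossing $x$ is $R$--deep whenever the first crossing of $B(x,r+R)$ lies in $B(x,r-R)$. This has probability at least $1-\eps/2$, and the lemma follows by taking expectations.
\end{proof}

Fix a marking of $K$. It identifies each tetrahedron at a $1$--deep crossing with a tetrahedron of $T_L$, called its \emph{type}. If the patch switches crossings, this identification exchanges the poles. It respects face gluings, and it either preserves orientation throughout the patch or reverses it throughout.

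Fix a tetrahedron $t_0$ of $\wT_L$, and a set $T_0\subset\wT_L$ containing one tetrahedron of each type. Given $R$, a \emph{site} is a tetrahedron of $\wT_K$ that has the type of $t_0$ and lies over an $R$--deep crossing. The group $\Gamma_K$ acts freely on sites, and we let $m$ be the number of orbits.

A \emph{gallery} is a sequence of tetrahedra glued consecutively along triangles. For a site $s$, every sufficiently short gallery starting at $t_0$ can be copied to a gallery starting at $s$. This defines the \emph{chart} $\phi_s$. We will use charts only on finitely many cells of $\wT_L$ and $X_L$, selected independently of $K$. The next lemma refers to any such finite collection.

\begin{lemma}\label{lem:chart}
If $R$ is large enough, then the charts are well defined, satisfy $\phi_{gs}=g\phi_s$ for $g\in\Gamma_K$, and have the following properties.
\begin{enumerate}
\item $\phi_s$ preserves types and incidences, and multiplies orientations by a sign $\sgn(s)$. It maps the tetrahedra and squares around a stellating edge bijectively to those around its image.
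\item $\phi_s$ maps a finite convex subcomplex of $X_L$ isomorphically onto a convex subcomplex of $X_K$.
\item If $\gamma\in\Gamma_L$ and $s'=\phi_s(\gamma t_0)$ is a site, then $\phi_{s'}=\phi_s\gamma$ and $\sgn(s')=\sgn(s)$. If $\phi_s(e)=\phi_{s'}(e')$ for edges $e,e'$ of $X_L$, then $e=\gamma e'$ for a unique $\gamma\in\Gamma_L$, and $s'=\phi_s(\gamma t_0)$.
\item As $s$ runs over representatives of the $m$ orbits and $t$ runs over $T_0$, the $\phi_s(t)$ project to distinct tetrahedra of $T_K$. These include all tetrahedra at $2R$--deep crossings.
\end{enumerate}
\end{lemma}

\begin{proof}
By simple connectivity, two galleries in $\wT_L$ with the same ends differ by backtracks and finitely many moves across edges. Two tetrahedra with a common vertex are joined by a gallery around that vertex. Only finitely many such galleries and moves are needed, and for large $R$ all of them can be copied inside the patch of $s$. This shows that $\phi_s$ is well defined, and proves (1).

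On the link of a pole, $\phi_s$ is induced by the patch isomorphism. Faces deep in a patch are equal, or adjacent, in $K$ exactly when they are so in $\LL$. Thus $\phi_s$ embeds the links of a convex subcomplex as full subgraphs, which gives (2).

The first part of (3) follows by concatenating galleries. For the second, take a tetrahedron $t'$ containing $e'$. By (1), $\phi_{s'}(t')=\phi_s(t)$ for some $t$ containing $e$. These have the same type, so $t=\gamma t'$ and $e=\gamma e'$. The element $\gamma$ is unique because $\Gamma_L$ acts freely on edges. Copying a gallery from $t'$ back to $t_0$ gives $s'=\phi_s(\gamma t_0)$.

For (4), the type of $\phi_s(t)$ determines $t$, and then the gallery from $t$ back to $t_0$ determines $s$. If we start at a $2R$--deep crossing, this gallery ends at a site.
\end{proof}

In particular, if at least $(1-\eps)c(K)$ crossings are $2R$--deep, then
\begin{equation}\label{eq:m}
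(1-\eps)\,c(K)\le m\,c(L)\le c(K).
\end{equation}

\section{Geometry of the biperiodic link}\label{sec:model}

In this section, we show that geodesics of $X_L$ between visually distinct points must pass through a finite set of edges. This is a version of estimates of Floyd \cite{Floyd} and Karlsson \cite{Karlsson}. We use the ball model, with center $o$ and Euclidean distance $|\cdot|$. Recall that $p$ sends every pole of $\wT_L$ to a parabolic fixed point.

\begin{lemma}\label{lem:vis}
For each $\rho>0$ there is a finite nonempty set $E(\rho)$ of edges of $X_L$ with the following property. If $a,b\in V_L$ and $|p(a)-p(b)|\ge\rho$, then every geodesic from $a$ to $b$ contains an edge of $E(\rho)$.
\end{lemma}

\begin{proof}
There are finitely many orbits of edges. So we can choose an invariant family of horoballs $\mathcal B_v$, based at the points $p(v)$ for $v\in V_L$, such that the horoballs of adjacent poles intersect. Let $r(v)$ be the Euclidean diameter of $\mathcal B_v$. Then $|p(v)-p(v')|\le r(v)+r(v')$ for every edge $vv'$. Call the left side the \emph{span} of the edge.

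For any $\eps>0$, only finitely many poles have $r(v)\ge\eps/2$. The neighbors of a pole $v$ form finitely many orbits under its parabolic stabilizer, so their images accumulate only at $p(v)$. Hence only finitely many edges have span at least $\eps$.

Fix a pole $w$. We claim that there is a constant $A_1$ with
\begin{equation}\label{eq:decay}
r(v)\le A_1(1+d(w,v))^{-2}\quad\text{for all }v\in V_L.
\end{equation}
Consider a hyperbolic geodesic of length $u$ between two points of $\Gamma_Lo$. Replace its excursions into disjoint cusp neighborhoods, of lengths $u_i$, by horospherical paths, of lengths $2\sinh(u_i/2)$. The new path has length at most $u+2\sinh(u/2)$. Since $\Gamma_L$ acts cocompactly outside the cusp neighborhoods, we obtain Floyd's bound $|\gamma|=O(e^{d(o,\gamma o)/2})$ on word length.

Now let $u=d(o,\mathcal B_v)$, so $r(v)\le2e^{-u}$. We may ignore the finitely many $v$ with $u=0$. The stabilizer of $v$ is cocompact on $\partial\mathcal B_v$. Therefore $v$ is the image of one of two fixed poles under some $\gamma$ with $d(o,\gamma o)\le u+O(1)$. Then $d(w,v)=O(1+|\gamma|)=O(e^{u/2})$, which proves \eqref{eq:decay}.

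Let $(v_k)$ be a geodesic from $a$ to $b$, and let $v_j$ be a vertex on it nearest to $w$. Then $d(w,v_k)\ge|k-j|/2$. By \eqref{eq:decay}, there is $n$, depending only on $\rho$, such that all edges other than the $2n$ edges nearest to $v_j$ have total span less than $\rho/2$. So some edge has span at least $\rho/4n$. Let $E(\rho)$ be any finite nonempty set containing all such edges.
\end{proof}

Let $H(\rho)$ be the convex hull of $E(\rho)$, and let $|H(\rho)|$ be its number of edges. A geodesic from a vertex to its gate in $H(\rho)$ contains no edge of $H(\rho)$. Thus
\begin{equation}\label{eq:gate}
|p(a)-p(\pi_{H(\rho)}(a))|<\rho\quad\text{for all }a\in V_L.
\end{equation}

For a compact set $Q\subset\HH^3$ and $z_0,\dots,z_3\in\partial\HH^3$, let $\nu(z_0,\dots,z_3)$ be the signed volume of the intersection of $Q$ with the ideal simplex on these points. In the Klein model, $\nu$ is the integral of a bounded density over an oriented Euclidean simplex. So $\nu$ is alternating, has zero coboundary, and is uniformly continuous on $(\partial\HH^3)^4$. It vanishes on quadruples of sufficiently small diameter. By \eqref{eq:deg},
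\begin{equation}\label{eq:Q}
\sum_{t\in\wT_L}\nu(p(t))=\vol(Q).
\end{equation}

\section{Cocycles and lower volume bounds}\label{sec:lower}

In this section, we construct a cocycle on $\Omega_K$ from the geometry of $N$, and show how such a cocycle bounds $\vol(K)$ from below.

Define the \emph{size} $\ell(\sigma)$ of $\sigma=(x_0,\dots,x_3)\in\Omega_K^4$ to be the least diameter of a set $\{a_0,\dots,a_3\}\subset V_K$, where $a_i=x_i$ if $x_i$ is a pole, and $a_i\in P_{x_i}$ if $x_i$ is a link vertex.

\begin{prop}\label{prop:cocycle}
Let $\eta>0$. For all large $R$, depending only on $L$ and $\eta$, every marked link $K$ has a cocycle $\kappa$ such that
\[
\langle\kappa,T_K\rangle\ge m\,(\vol(N)-2\eta)\qquad\text{and}\qquad|\kappa(\sigma)|\le\vtet+2\eta+\eta\,\ell(\sigma)\ \text{ for all }\sigma.
\]
\end{prop}

\begin{prop}\label{prop:smear}
Let $\kappa$ be a cocycle on $\Omega_K$ with $|\kappa|\le\alpha+\beta\ell$, where $\alpha,\beta\ge0$. For every compact geodesic tetrahedron $\Delta\subset\HH^3$ of diameter $\lambda$,
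\[
\vol(\Delta)\,\langle\kappa,T_K\rangle\le\alpha\vol(K)+\beta\,(15+384\pi\lambda)\,c(K).
\]
\end{prop}

\subsection{The view from a site}
Let $C\subset X_L$ be a finite convex subcomplex, to be chosen below. For a site $s$, define
\[
q_s=p\circ\phi_s^{-1}\circ\pi_{\phi_s(C)}\colon V_K\to\partial\HH^3.
\]
We extend $q_s$ to link vertices. By Lemma~\ref{lem:cat}, we can choose one of the four diagonal directions in each $P_\xi$, equivariantly. Use coordinates in which it is $(1,1)$. Two vertices of $P_\xi$ are separated exactly by the hyperplanes of the rows and columns between them, and only finitely many hyperplanes cross $\phi_s(C)$. So for $a\in P_\xi$, the sequence $q_s(a+(k,k))$ is eventually constant, with a value independent of $a$. Call this value $q_s(\xi)$. Note that $q_{gs}(gx)=q_s(x)$ for $g\in\Gamma_K$.

\begin{lemma}\label{lem:view}
Suppose $C$ contains every square with an edge in $H(\rho)$.
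\begin{enumerate}
\item If $a,b\in V_K$ and $|q_s(a)-q_s(b)|\ge\rho$, then every geodesic from $a$ to $b$ contains an edge of $\phi_s(E(\rho))$.
\item If $a\in P_\xi$ and $|q_s(a)-q_s(\xi)|\ge\rho$, then $\phi_s(H(\rho))$ contains the edges from $a$ to $a+(1,0)$ and to $a+(0,1)$.
\item An edge of $X_K$ lies in $\phi_s(H(\rho))$ for at most $|H(\rho)|$ sites $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The gates of the geodesic form a geodesic in $\phi_s(C)$. By Lemma~\ref{lem:vis}, it contains $\phi_s(e)$ for some $e\in E(\rho)$. So an edge of the original geodesic projects to $\phi_s(e)$. If these two edges were different, they would be joined by a strip of squares along their common hyperplane, and the square of this strip at $\phi_s(e)$ would not lie in $\phi_s(C)$. But $\phi_s(C)$ contains all squares at $\phi_s(e)$.

(2) Apply (1) to the two L-shaped geodesics in $P_\xi$ from $a$ to $a+(k,k)$. For large $k$, their second legs miss the finite set $\phi_s(E(\rho))$. So the horizontal ray and the vertical ray from $a$ both contain edges of this set. The path through $a$ joining these edges is a geodesic, so it lies in the convex set $\phi_s(H(\rho))$.

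(3) By Lemma~\ref{lem:chart}(3), $\phi_s(e)=\phi_{s'}(e)$ implies $s=s'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cocycle}]
We make the following choices in order. None depends on $K$.
\begin{itemize}
\item Choose a compact set $Q$ in the interior of a fundamental polyhedron for $\Gamma_L$, with $\vol(Q)\ge\vol(N)-\eta$. This determines $\nu$.
\item Choose $\rho_0$ so that $\nu$ vanishes on quadruples of diameter less than $3\rho_0$. Put $A=6|H(\rho_0)|$.
\item Choose $\rho$ so that $|\nu|\le\eta/A$ whenever two arguments are within $\rho$ of each other. Let $S$ be the finite set of $\gamma\in\Gamma_L$ for which $\gamma H(\rho)$ and $H(\rho)$ share an edge.
\item Let $U$ be the finite set of $t\in\wT_L$ such that either $p(t)$ meets $Q$, or the stellating edge of $t$ lies in a square with an edge in $H(\rho_0)$.
\item Choose $\tau$ so that moving each argument by less than $2\tau$ changes $\nu$ by at most $\eta/(|S|+|U|)$.
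\item For each $t\in U$, each pole $v$ of $t$ and each link vertex $\xi$ of $t$, consider the block in $P_\xi$ with corners $v+(\pm j,\pm j)$. Choose $j$ so that $p$ sends these corners to within $\tau$ of $p(\xi)$, and so that $E(\tau)$ lies at distance less than $2j$ from $v$. This is possible because the vertices of $P_\xi$ form finitely many orbits under the parabolic stabilizer of $\xi$.
\item Choose $C$ to contain these blocks, all $\gamma H(\tau)$ with $\gamma\in S$, and all squares with an edge in $H(\rho_0)$, $H(\rho)$ or $H(\tau)$. Finally, take $R$ large enough for Lemma~\ref{lem:chart} to apply to all these cells and their translates by $S$.
\end{itemize}
Define
\[
\kappa(\sigma)=\sum_{\text{sites }s}\sgn(s)\,\nu(q_s\sigma).
\]

\smallskip\noindent\emph{Step 1: The sum is finite.}
Call $s$ \emph{active} for $\sigma=(x_0,\dots,x_3)$ if $\nu(q_s\sigma)\ne0$. Choose $a_0,\dots,a_3$ realizing $\ell(\sigma)$. At an active site, either $|q_s(x_i)-q_s(a_i)|\ge\rho_0$ for some $i$, or $|q_s(a_i)-q_s(a_k)|\ge\rho_0$ for some $i,k$. By Lemma~\ref{lem:view}, there are at most
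\[
|H(\rho_0)|\,(4+6\ell(\sigma))\le A(1+\ell(\sigma))
\]
active sites. It follows that $\kappa$ is well defined, and that it is a cocycle.

\smallskip\noindent\emph{Step 2: The bound on $\kappa$.}
Call an active site \emph{fat} if the four points $q_s(x_i)$ are pairwise at least $\rho$ apart. By Step~1 and the choice of $\rho$, the other sites contribute at most $\eta(1+\ell(\sigma))$ in total. We show that the fat sites contribute at most $\vtet+\eta$.

There are finitely many fat sites. So we can replace each link vertex in $\sigma$ by a pole far along its diagonal, without changing $q_s\sigma$ at any of them. Thus we may assume that the $x_i$ are poles.

Join the median of $x_0,x_1,x_2$ to these three vertices by geodesic legs. Any two legs form a geodesic. If $s$ is fat, then Lemma~\ref{lem:view}(1) shows that at least two legs contain edges of $\phi_s(E(\rho))$. By convexity, the initial edges of those two legs lie in $\phi_s(H(\rho))$. Two pairs among three legs must have a leg in common. Hence, for any two fat sites $s$ and $s'$, the complexes $\phi_s(H(\rho))$ and $\phi_{s'}(H(\rho))$ share an edge.

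Fix one fat site $s$, if there is any. By Lemma~\ref{lem:chart}(3), every fat site has the form $s'=\phi_s(\gamma t_0)$ with $\gamma\in S$, and $\phi_{s'}=\phi_s\gamma$. For $x\in V_K$, consider the two poles
\[
y=\phi_{s'}^{-1}\pi_{\phi_{s'}(C)}(x),\qquad y'=\gamma^{-1}\phi_s^{-1}\pi_{\phi_s(C)}(x)
\]
of $X_L$. Both $\phi_s(C)$ and $\phi_{s'}(C)$ contain $\phi_{s'}(H(\tau))=\phi_s(\gamma H(\tau))$. So $y$ and $y'$ have the same gate in $H(\tau)$, namely the pullback of the gate of $x$ in $\phi_{s'}(H(\tau))$. By \eqref{eq:gate},
\[
|q_{s'}(x)-\gamma^{-1}q_s(x)|=|p(y)-p(y')|<2\tau.
\]
Let $\Delta_s$ be the ideal simplex with vertices $q_s\sigma$. The translates of $Q$ are disjoint, so
\[
\sum_{s'\text{ fat}}|\nu(q_{s'}\sigma)|\le\eta+\sum_{\gamma\in S}|\nu(\gamma^{-1}q_s\sigma)|=\eta+\sum_{\gamma\in S}\vol(\gamma Q\cap\Delta_s)\le\eta+\vtet.
\]

\smallskip\noindent\emph{Step 3: The value on $T_K$.}
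Unfolding the action of $\Gamma_K$ gives
\[
\langle\kappa,T_K\rangle=\sum_{s\bmod\Gamma_K}\sgn(s)\sum_{t\in\wT_K}\nu(q_st).
\]
Fix $s$, and suppose $\nu(q_st)\ne0$. Let $e$ be the stellating edge of $t$, and let $v$ be an endpoint of $e$. Some vertex $x$ of $t$ has $|q_s(v)-q_s(x)|\ge\rho_0$. If $x$ is the other pole, then $e\in\phi_s(E(\rho_0))$ by Lemma~\ref{lem:view}(1). If $x$ is a link vertex, then $e$ is one of the four edges of $P_x$ at $v$. It therefore lies in a square with one of the two edges in Lemma~\ref{lem:view}(2). In both cases $t\in\phi_s(U)$. The chart is injective on $U$, because $C$ contains the stellating edges of $U$. So the term for $s$ equals $\sum_{t\in U}\nu(q_s\phi_st)$, with $t$ oriented as in $\wT_L$.

Let $t\in U$. If $v$ is a pole of $t$, then $q_s\phi_s(v)=p(v)$. If $\xi$ is a link vertex of $t$, then $\phi_s$ carries the chosen block about $v$ in $P_\xi$ to the block about $\phi_s(v)$ in $P_{\phi_s(\xi)}$. Let $\phi_s(a)$ be its corner in the chosen diagonal direction. A staircase ray from $\phi_s(a)$ in that direction stays at distance at least $2j$ from $\phi_s(v)$, so it contains no edge of $\phi_s(E(\tau))$. By Lemma~\ref{lem:view}(1), $q_s\phi_s(\xi)$ is within $\tau$ of $p(a)$, and hence within $2\tau$ of $p(\xi)$. By \eqref{eq:Q} and the choice of $\tau$,
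\[
\sum_{t\in U}\nu(q_s\phi_st)\ge\sum_{t\in U}\nu(p(t))-\eta=\vol(Q)-\eta\ge\vol(N)-2\eta.
\]
Summing over the $m$ orbits completes the proof.
\end{proof}

\subsection{Smearing}
To prove Proposition~\ref{prop:smear}, we need a map from the hyperbolic structure on $M$ to $X_K$ that is Lipschitz on average. Call a point of $\HH^3$ \emph{generic} if it lies on no straightened triangle of $\wT_K$. For a geodesic segment $[x,y]$ in general position, let $I(x,y)$ be the number of straightened triangles that it meets, counted with multiplicity.

\begin{lemma}\label{lem:F}
There is an equivariant Borel map $F\colon\HH^3\to V_K$, taking finitely many values on each compact set, such that
\[
d(F(x),F(y))\le16\,I(x,y)+4
\]
for segments in general position. Moreover, $F$ maps a sufficiently small horoball about each link vertex $\xi$ into $P_\xi$.
\end{lemma}

\begin{proof}
Let $v(t)$ be the upper pole of $t$. For generic $x$, let $\mu_x$ be the integer-valued signed measure on $V_K$ that receives mass $\deg_t(x)$ at $v(t)$ from each $t$. It has finite support, and total mass $1$ by \eqref{eq:deg}.

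A hyperplane divides $V_K$ into two halfspaces $h$ and $h^*$. Say that $x$ \emph{prefers} $h$ if $\mu_x(h)\ge1$. Exactly one of $h$ and $h^*$ is preferred. These preferences need not be consistent, so we take a vote. Put
\[
b_x(h)=\#\{\text{preferred halfspaces }k\subseteq h\}-\#\{\text{preferred halfspaces }k\subseteq h^*\}.
\]
Both numbers are finite, since a preferred halfspace meets the support of $\mu_x$. Clearly $b_x(h^*)=-b_x(h)$, and $b_x$ is monotone under inclusion. Furthermore,
\begin{equation}\label{eq:chain}
h\subsetneq k\subsetneq h'\quad\Longrightarrow\quad b_x(h')\ge b_x(h)+1,
\end{equation}
because whichever of $k$ and $k^*$ is preferred contributes to the difference.

Halfspaces with $b_x>0$ intersect pairwise, since $h\subseteq k^*$ implies $b_x(h)\le-b_x(k)$. They include every halfspace that contains the support of $\mu_x$. So each of them meets the finite convex hull $Y_x$ of this support, and all but finitely many contain $Y_x$. Hence some vertex of $Y_x$ lies in all of them. Choose such a vertex $F(x)$ measurably on a fundamental domain, and extend equivariantly. At a nongeneric point, use the upper pole of a straightened tetrahedron containing that point.

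Local finiteness of the straightened tetrahedra shows that $F$ takes finitely many values on compact sets. A small horoball about $\xi$ meets only tetrahedra with vertex $\xi$. Their poles lie in the convex set $P_\xi$, so $F$ maps this horoball into $P_\xi$.

Two tetrahedra that share a triangle share a pole, so their upper poles are at distance at most $2$. Crossing that triangle moves a unit of mass between these poles. Therefore $x$ and $y$ have different preferences on $n\le2I(x,y)$ hyperplanes, and $|b_x-b_y|\le2n$.

If $h$ contains $F(x)$ but not $F(y)$, then $b_x(h)\ge0\ge b_y(h)$, so $0\le b_x(h)\le2n$. Such halfspaces of one color are nested, by Lemma~\ref{lem:cat}. By \eqref{eq:chain}, there are at most $4n+2$ of each color. Thus $d(F(x),F(y))\le8n+4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smear}]
Choose an invariant family of disjoint horoballs as in Lemma~\ref{lem:F}. Let $\overline F\colon\HH^3\to\Omega_K$ equal $\xi$ on the horoball about $\xi$, and equal $F$ elsewhere. Let $\mathcal G$ be the full isometry group of $\HH^3$, with Haar measure normalized so that $\Gamma_K\backslash\mathcal G$ has mass $\vol(K)$. Let $\sgn(g)=\pm1$ record whether $g$ preserves orientation. Order the vertices of $\Delta$ positively, and write $\overline F(g\Delta)$ for the quadruple of labels of the vertices of $g\Delta$. We claim that
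\begin{equation}\label{eq:smear}
\int_{\Gamma_K\backslash\mathcal G}\sgn(g)\,\kappa(\overline F(g\Delta))\,dg=\vol(\Delta)\,\langle\kappa,T_K\rangle.
\end{equation}

This is Thurston's smearing identity \cite[Chapter 6]{Thurston}, and we recall its proof in this setting. Given a singular simplex of $M$, evaluate $\kappa$ on the labels of the vertices of a lift. This defines a singular cocycle $\overline\kappa$. It vanishes on simplices inside the cusp neighborhoods, so it has compact support. By the prism operator, its class in $H^3_c(M)$ is the same for all equivariant labelings that equal $\xi$ near each $\xi$. One such labeling assigns to each point a vertex of $\wT_K$ with largest barycentric coordinate. Applying it to a locally finite subdivision of $T_K$ gives $\langle\overline\kappa,[M]\rangle=\langle\kappa,T_K\rangle$.

Partition $\HH^3$, equivariantly and locally finitely, into Borel sets of diameter at most $\delta$ on which $\overline F$ is constant. Choose a point in each set, equivariantly, and move each vertex of $g\Delta$ to the chosen point of its set. Integrating the resulting straight simplices against $\sgn(g)\,dg$ gives a locally finite chain $z_\delta$ in $M$. It is a cycle, because each face of $\Delta$ is fixed pointwise by a reflection. So it represents a multiple $a_\delta[M]$ of the fundamental class. Integrating a compactly supported $3$--form shows that $a_\delta\to\vol(\Delta)$ as $\delta\to0$. The left side of \eqref{eq:smear} equals $\langle\overline\kappa,z_\delta\rangle$ for every $\delta$, and the claim follows.

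By Lemma~\ref{lem:F}, for almost every $g$,
\[
\ell(\overline F(g\Delta))\le\operatorname{diam}F(g\Delta)\le4+16\sum_{[x,y]}I(gx,gy),
\]
where the sum is over the six edges of $\Delta$. The triangulation $T_K$ has $8c(K)$ triangles, and each straightens to a triangle of area at most $\pi$. By Crofton's formula, the integral of $I(gx,gy)$ over $\Gamma_K\backslash\mathcal G$ is $d(x,y)/2$ times their total area. This is at most $4\pi\lambda\,c(K)$. Since $4\vol(K)\le4\voct\,c(K)\le15\,c(K)$, we obtain
\[
\int_{\Gamma_K\backslash\mathcal G}\ell(\overline F(g\Delta))\,dg\le(15+384\pi\lambda)\,c(K).
\]
The proposition now follows from \eqref{eq:smear}.
\end{proof}

\section{Convergence of volume densities}\label{sec:conv}

In this section, we prove the matching upper bound and deduce Theorem~\ref{thm:main}. We use the theorem of Gromov and Thurston that $\vol(N)/\vtet$ is the infimum of the $\ell^1$--norms of real relative fundamental cycles of the compact core of $N$; see \cite[\S6.5]{Thurston} and \cite{Francaviglia}.

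\begin{prop}\label{prop:upper}
For each $\eta>0$ there is $A_2$, depending only on $L$ and $\eta$, such that the following holds for all large $R$. If $K$ has a marking in which at least $(1-\eps)c(K)$ crossings are $2R$--deep, then
\[
\vol(K)\le m\,(\vol(N)+\eta)+A_2\,\eps\,c(K).
\]
\end{prop}

\begin{proof}
Take a relative fundamental cycle of norm at most $(\vol(N)+\eta)/\vtet$. Label the universal cover of the compact core equivariantly by $\Omega_L$, giving each boundary plane the label of its cusp. Labeling vertices defines a chain map to the $\Gamma_L$--coinvariants of the alternating chains on $\Omega_L$. This map does not increase norms, and it kills chains of positive dimension in the boundary. As in the proof of \eqref{eq:smear}, it takes the fundamental class to the class of $T_L$. Hence there is an identity of finite chains on $\Omega_L$,
\[
T_0=z+\partial w+\sum_i r_i(\gamma_i\sigma_i-\sigma_i),\qquad \vtet\|z\|_1\le\vol(N)+\eta,
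\]
with $r_i\in\R$, $\gamma_i\in\Gamma_L$ and $\sigma_i\in\Omega_L^4$. Take $R$ large enough for the charts to be defined on everything that appears here.

For a site $s$, let $J_s(\sigma)=\sgn(s)\vol(p(\phi_s\sigma))$, computed in the hyperbolic structure on $M$. This depends only on the orbit of $s$. It vanishes on $\partial w$, and its absolute value on each simplex is at most $\vtet$.

All but at most $\eps\,c(K)$ orbits of sites lie over $2R$--deep crossings. For such a site $s$, the tetrahedron $s_i=\phi_s(\gamma_it_0)$ is also a site, and $J_s(\gamma_i\sigma_i)=J_{s_i}(\sigma_i)$ by Lemma~\ref{lem:chart}(3). The map $s\mapsto s_i$ is injective on orbits, since galleries can be reversed. So all but $2\eps\,c(K)$ of the terms in $\sum_s(J_s(\gamma_i\sigma_i)-J_s(\sigma_i))$ cancel, where $s$ runs over the orbits. Therefore
\[
\sum_sJ_s(T_0)\le m\,(\vol(N)+\eta)+2\vtet\,\eps\,c(K)\sum_i|r_i|.
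\]
By Lemma~\ref{lem:chart}(4), the left side is the sum \eqref{eq:vol} for $\vol(K)$ with at most $4\eps\,c(K)$ terms omitted. We may take $A_2=\vtet(4+2\sum_i|r_i|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a compact tetrahedron $\Delta$ of diameter $\lambda$, and fix $0<\eta<\vol(N)/2$. Choose $R$ large enough for Propositions~\ref{prop:cocycle} and~\ref{prop:upper}. By Lemma~\ref{lem:mark}, the $K_n$ have markings in which the proportion of $2R$--deep crossings tends to $1$. By \eqref{eq:m}, their numbers $m_n$ of orbits of sites satisfy $m_n/c(K_n)\to1/c(L)$.

Proposition~\ref{prop:upper} gives
\[
\limsup_{n\to\infty}\frac{\vol(K_n)}{c(K_n)}\le\frac{\vol(N)+\eta}{c(L)}.
\]
Propositions~\ref{prop:cocycle} and~\ref{prop:smear} give
\[
\vol(\Delta)\,\frac{\vol(N)-2\eta}{c(L)}\le(\vtet+2\eta)\liminf_{n\to\infty}\frac{\vol(K_n)}{c(K_n)}+\eta\,(15+384\pi\lambda).
\]
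First let $\eta\to0$ with $\Delta$ fixed, and then let $\vol(\Delta)\to\vtet$. Both bounds become $\vol(N)/c(L)$.
\end{proof}

\section{Geometrically maximal knots}\label{sec:max}

In this section, $K$ is any hyperbolic link with a minimal crossing diagram. The triangulation $T_K$ and formula \eqref{eq:vol} do not require alternation. Following Adams \cite{Adams}, we group the tetrahedra into bipyramids. A straightened bipyramid may wind several times around its axis, so we use only estimates that allow for this.

Send the poles to $\partial\HH^3$ equivariantly, so that upper poles, lower poles and link vertices have disjoint images. For a face $f$ with $k=|f|$ sides, move the two poles of its bipyramid to $\infty$ and $0$. Let $w_1,\dots,w_k\in\CC^*$ be the other vertices, in the cyclic order given by the orientation. The tetrahedra have shapes $z_j=w_{j+1}/w_j$, with $\prod z_j=1$. Let $\beta(f)=\sum_j\vol(z_j)$ be their total signed volume. Call $f$ \emph{$\eps$--regular} if $k=4$ and $|z_j-i|<\eps$ for all $j$. Define the \emph{defect}
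\[
\operatorname{def}(f)=\voct+\tfrac32(|f|-4)-\beta(f).
\]

\begin{lemma}\label{lem:defect}
Every face has nonnegative defect, and $\sum_f\operatorname{def}(f)\le\voct\,c(K)-\vol(K)$. For each $\eps>0$ there is $\delta>0$, independent of $K$, such that $\operatorname{def}(f)\ge\delta|f|$ unless $f$ is $\eps$--regular.
\end{lemma}

\begin{proof}
A minimal diagram has no monogons. If $k=2$, then $\beta(f)=0$. If $k=3$, then a $3$--$2$ move gives $\beta(f)\le2\vtet$. If $k\ge5$, then $\beta(f)\le k\vtet$. In each of these cases, $\operatorname{def}(f)\ge k/100$.

Let $k=4$, and suppose $\beta(f)\ge3.5$. Then each $\vol(z_j)\ge3.5-3\vtet>0.4$, so the $z_j$ lie in a fixed compact subset of the upper half-plane. Their arguments $\theta_j\in(0,\pi)$ must sum to $2\pi$. Let $\Lambda$ be the Lobachevsky function. We have $\vol(z_j)\le2\Lambda(\theta_j/2)$, with equality only if $|z_j|=1$, and $\Lambda$ is strictly concave on $(0,\pi/2)$. Hence $\beta(f)\le8\Lambda(\pi/4)=\voct$, with equality only if every $z_j=i$. Compactness now gives $\delta$.

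Finally, there are $c(K)+2$ faces, and $\sum_f|f|=4c(K)$. By \eqref{eq:vol}, the defects sum to $\voct\,c(K)+2\voct-12-\vol(K)$, and $2\voct<12$.
\end{proof}

A diagram can consist almost entirely of quadrilaterals and still be wrapped around a thin cylinder. The next lemma rules this out for $\eps$--regular faces.

\begin{lemma}\label{lem:grid}
For each $R$ there is $\eps>0$ with the following property. If every face that meets $B(x,2R+4)$ is $\eps$--regular, then $x$ is $R$--good for $\W$, and every edge of $B(x,2R+4)$ joins an overcrossing to an undercrossing.
\end{lemma}

\begin{proof}
Suppose an edge of this ball passes under at both ends. The edge of $T_K$ joining it to the upper pole lies in exactly four tetrahedra, two from each adjacent face. A tetrahedron of shape $i$ has dihedral angle $\pi/4$ along every edge from a pole to a link vertex. So the product of the four shape parameters at this edge has argument close to $\pi$. But this product is $1$, because the tetrahedra close up around the edge. The same argument at the lower pole excludes an edge that passes over at both ends.

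Fix an upper pole $v$ of $\wT_K$, and move $p(v)$ to $\infty$. The link of $v$ is a copy of the projection sphere. So each crossing $y$ determines a link vertex adjacent to $v$, lying on the overstrand at $y$. Let $w(y)\in\CC$ be its image. For an $\eps$--regular face with alternating edges, the points $w(y)$ at its four crossings are the points $w_1,\dots,w_4$ of its bipyramid, up to a similarity. They are therefore close, relative to their size, to the corners of a square. All these squares have the same orientation.

Since the faces near $x$ are quadrilaterals, they develop to a cellular local homeomorphism $\psi$ from the block $[-R-1,R+1]^2$ of the square grid to the projection sphere, with $\psi(0)=x$. Normalize $w$ by a similarity so that $w\psi$ fixes $0$ and $1$. Passing from each square to its neighbors, we see that $w\psi$ tends to the identity on the vertices of the block as $\eps\to0$, uniformly in $K$. For small $\eps$, the map $\psi$ is thus injective on vertices, and $x$ is $R$--good.
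\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Suppose $K_n$ is geometrically maximal. Fix $R$, and choose $\eps$ by Lemma~\ref{lem:grid}. By Lemma~\ref{lem:defect}, only $o(c(K_n))$ crossings lie on faces that are not $\eps$--regular. The projection graphs are $4$--valent, so all but $o(c(K_n))$ crossings satisfy the hypothesis of Lemma~\ref{lem:grid}. This proves (1).

A quotient of $\W$ with four crossings has volume $4\voct$ \cite[Section 3]{gmax}. So (2) follows from (1) and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
By Theorem~\ref{thm:max}, $K_n$ converges locally to $\W$. A crossing lies on at most four faces, so for each $R$ only $o(c(K_n))$ faces meet a crossing that is not $R$--good. It follows that the Tait graph of $K_n$, which has $c(K_n)$ edges, has $c(K_n)/2+o(c(K_n))$ vertices, and that these graphs converge locally to the square grid. The number of spanning trees of the Tait graph is $\det(K_n)$.

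Lyons proved that, for locally convergent finite connected graphs of bounded average degree, the logarithm of the number of spanning trees, divided by the number of vertices, converges to the tree entropy of the limit \cite[Theorem 3.2]{Lyons}. The tree entropy of the square grid is $\voct/\pi$. Hence $2\pi\log\det(K_n)/c(K_n)\to\voct$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} C.~Adams, \emph{Bipyramids and bounds on volumes of hyperbolic links}, Topology Appl. \textbf{222} (2017), 100--114.

\bibitem{AST} I.~Agol, P.~Storm, and W.~Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.~Dunfield, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

\bibitem{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no.~23.

\bibitem{CKR} G.~Calinescu, H.~Karloff, and Y.~Rabani, \emph{Approximation algorithms for the $0$-extension problem}, SIAM J. Comput. \textbf{34} (2005), 358--372.

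\bibitem{CK} A.~Champanerkar and I.~Kofman, \emph{Determinant density and biperiodic alternating links}, New York J. Math. \textbf{22} (2016), 891--906.

\bibitem{gmax} A.~Champanerkar, I.~Kofman, and J.~Purcell, \emph{Geometrically and diagrammatically maximal knots}, J. Lond. Math. Soc. (2) \textbf{94} (2016), 883--908.

\bibitem{gbal} A.~Champanerkar, I.~Kofman, and J.~Purcell, \emph{Geometry of biperiodic alternating links}, J. Lond. Math. Soc. (2) \textbf{99} (2019), 807--830.

\bibitem{Chepoi} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. \textbf{24} (2000), 125--179.

\bibitem{Floyd} W.~Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. \textbf{57} (1980), 205--218.

\bibitem{Francaviglia} S.~Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004), no.~9, 425--459.

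\bibitem{HP} J.~Howie and J.~Purcell, \emph{Geometry of alternating links on surfaces}, Trans. Amer. Math. Soc. \textbf{373} (2020), 2349--2397.

\bibitem{HO} M.~Hull and D.~Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. \textbf{13} (2013), 2635--2665.

\bibitem{Karlsson} A.~Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra \textbf{31} (2003), 5361--5376.

\bibitem{Kwon} A.~Kwon, \emph{Fully augmented links in the thickened torus}, Algebr. Geom. Topol. \textbf{25} (2025), 1411--1432.

\bibitem{Lyons} R.~Lyons, \emph{Asymptotic enumeration of spanning trees}, Combin. Probab. Comput. \textbf{14} (2005), 491--522.

\bibitem{Menasco} W.~Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology \textbf{23} (1984), 37--44.

\bibitem{Thurston} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton University lecture notes, 1979.

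\bibitem{Weeks} J.~Weeks, \emph{Computation of hyperbolic structures in knot theory}, Handbook of knot theory, Elsevier, 2005, 461--480.

\bibitem{Weinbaum} C.~Weinbaum, \emph{The word and conjugacy problems for the knot group of any tame, prime, alternating knot}, Proc. Amer. Math. Soc. \textbf{30} (1971), 22--26.

\bibitem{Wise} D.~Wise, \emph{From riches to raags: 3-manifolds, right-angled Artin groups, and cubical geometry}, CBMS Regional Conference Series in Mathematics, vol.~117, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
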